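# The isoperimetric inequality for the transfinite diameter in ℂⁿ, and symmetrization for the complex Monge–Ampère operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, among compact subsets of ℂⁿ of given volume, complex ellipsoids minimize the transfinite diameter, and that they are the only minimizers up to pluripolar sets. For n = 1 this is Pólya's theorem of 1928. We deduce that concentric balls minimize the Bedford–Taylor capacity among subsets of a ball of given volume. We also obtain a symmetrization principle for plurisubharmonic functions that needs no circular symmetry. It yields Talenti and Faber–Krahn theorems for the complex Monge–Ampère operator. The transfinite diameter of the domain cannot be replaced by its volume in these results: we disprove the Błocki–Zwonek monotonicity conjecture in every dimension n ≥ 2.

## 1. Introduction

Write $dd^c=\frac i\pi\partial\bar\partial$ and $\mathrm{MA}(u)=(dd^cu)^n$, so that $\mathrm{MA}(\log|z|)$ is the unit mass at $0$. Lebesgue measure is $\mu$, and $|S|=\mu(S)$. Let $B_r$ be the ball of radius $r$ about $0$, $B=B_1$, and $\omega=|B|$. An *ellipsoid* is the image of $\bar B$ under an invertible complex affine map.

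Let $e_1,\dots,e_N$ be the monomials of degree at most $d$, and let $\ell_d$ be the sum of their degrees. The Fekete–Leja transfinite diameter of a compact set $K\subset\mathbb C^n$ is
$$\delta(K)=\lim_{d\to\infty}\ \max_{x_1,\dots,x_N\in K}|\det(e_i(x_j))|^{1/\ell_d}.$$
The limit exists by Zaharjuta's theorem [Z]. Define the *transfinite radius* $R(K)=\delta(K)/\delta(\bar B)$. For a bounded domain $\Omega$, let $R(\Omega)$ be the supremum of $R(K)$ over compact $K\subset\Omega$. Then $R$ is monotone under inclusion, and a ball of radius $r$ has $R=r$. The Bedford–Taylor capacity is
$$\mathrm{Cap}(K,\Omega)=\sup\Big\{\int_K\mathrm{MA}(v):\ v\in\mathrm{PSH}(\Omega),\ -1\le v\le0\Big\}.$$

### What was known

In the plane, Pólya [P] proved $|K|\le\pi\delta(K)^2$, and Schwarz symmetrization solves the extremal problems for capacities, eigenvalues and Poisson's equation. For the real Monge–Ampère operator there is a parallel theory, due to Talenti [Ta] and Tso [Ts]. For the complex operator, the obstacle is that Schwarz symmetrization destroys plurisubharmonicity. The best previous results that I know for $n\ge2$ are the following.

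* **Symmetrization.** Berman and Berndtsson [BB14] proved that Schwarz symmetrization does not increase the energy of *$S^1$-invariant* plurisubharmonic (psh) functions on the ball. They also showed that this fails on strictly pseudoconvex balanced domains other than ellipsoids.

* **Volume and capacity.** Estimates of Pólya type appear in [BJZ]. Åhag, Cegrell, Kołodziej, Phạm and Zeriahi [ACKPZ] found the optimal exponential rate in the volume–capacity inequality, with an extra polynomial factor. Deng, Wang, Wang and Zhou [DWWZ, Theorem 1.3] recently removed that factor, answering a question in [DGZ]. For compact $K\subset B$ they proved
$$\frac{|K|}{|B|}\le\exp\Big(\sum_{j=1}^n\frac1j\Big)\exp\big(-2n\,\mathrm{Cap}(K,B)^{-1/n}\big).\tag{1}$$

* **Exponential integrability.** The sharp logarithmic Moser–Trudinger inequality on the ball is proved in [DWWZ] and by Chen and Ma [CM]. The exponential form at the critical coefficient is proved in [DWWZ], without the best constant on the right.

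* **Green functions.** Błocki and Zwonek [BZw, Conjecture 1] conjectured that $e^{-2nt}|\{G<t\}|$ is nondecreasing on $(-\infty,0]$, where $G$ is the pluricomplex Green function of a pseudoconvex domain. They proved this for $n=1$, and observed that it is equivalent to a "pluricomplex isoperimetric inequality". Fornæss [F] disproved their stronger convexity conjecture, already for $n=1$.

### New results

**Theorem A (Pólya's inequality in ℂⁿ).** *Every compact set $K\subset\mathbb C^n$ satisfies*
$$|K|\le\omega\,R(K)^{2n}.$$
*If $|K|>0$, equality holds if and only if $K$ is the union of an ellipsoid and a pluripolar set.*

**Theorem B (isocapacitary inequality).** *Let $\Omega$ be a bounded hyperconvex domain and $K\subset\Omega$ compact. Then*
$$(|K|/\omega)^{1/2n}\le R(K)\le R(\Omega)\exp\big(-\mathrm{Cap}(K,\Omega)^{-1/n}\big).$$
*In particular, for $K\subset B$,*
$$\frac{|K|}{|B|}\le\exp\big(-2n\,\mathrm{Cap}(K,B)^{-1/n}\big).\tag{2}$$
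*If $|K|>0$, equality holds in (2) if and only if $K$ is the union of a ball $\bar B_r$ and a pluripolar set.*

Unlike (1), inequality (2) gives the exact minimum of the capacity at every volume, and all minimizers are identified.

For a bounded domain $\Omega$, let $\mathcal P(\Omega)$ be the set of $u\in\mathrm{PSH}(\Omega)\cap C(\bar\Omega)$ with $u=0$ on $\partial\Omega$ and $u\not\equiv0$.

**Theorem C (symmetrization).** *Let $u\in\mathcal P(\Omega)$ and $R=R(\Omega)$. There is a radial function $u^\sharp\in\mathcal P(B_R)$ with $\min u^\sharp=\min u$ such that, for all $t\le0$,*
$$\int_{\{u^\sharp<t\}}\mathrm{MA}(u^\sharp)=\int_{\{u<t\}}\mathrm{MA}(u),\qquad|\{u^\sharp<t\}|\ge|\{u<t\}|.$$

Thus $u\mapsto u^\sharp$ preserves plurisubharmonicity, the total mass and every weighted energy $\int\theta(u)\mathrm{MA}(u)$. It does not decrease $\int\Phi(u)\,d\mu$ for any continuous nonincreasing $\Phi\ge0$. All inequalities of Sobolev type on the ball therefore reduce to radial functions.

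**Corollary D.** *Let $u\in\mathcal P(\Omega)$ and $R=R(\Omega)$.*

**(a) Talenti comparison.** *Suppose $\mathrm{MA}(u)\le f\mu$ with $0\le f\in L^1(\Omega)$. Put $I_f(s)=\sup_{|S|\le s}\int_Sf\,d\mu$ and*
$$v(z)=-\int_{|z|}^RI_f(\omega r^{2n})^{1/n}\,\frac{dr}r .$$
*This is the radial solution on $B_R$ whose density is the Schwarz rearrangement of $f$, extended by zero. Then $|\{u<t\}|\le|\{v<t\}|$ for all $t\le0$, and $\|u\|_\infty\le|v(0)|$.*

**(b) Faber–Krahn inequality.** *Define the first Monge–Ampère eigenvalue by*
$$\lambda_1(\Omega)^n=\inf_{v\in\mathcal P(\Omega)}\frac{\int(-v)\,\mathrm{MA}(v)}{\int(-v)^{n+1}d\mu}.$$
*Then $\lambda_1(\Omega)\ge R^{-2}\lambda_1(B)$. For smooth strongly pseudoconvex $\Omega$, equality holds if and only if $\bar\Omega$ is an ellipsoid.*

**(c) Brezis–Merle inequality.** *If $M=\int\mathrm{MA}(u)<n^n$, then*
$$\int_\Omega e^{-2u}d\mu\le\frac n{n-M^{1/n}}\,|B_R|.$$

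**(d) Moser inequality.** *If $\int(-u)\mathrm{MA}(u)\le1$, then*
$$\int_\Omega e^{2n|u|^{1+1/n}}d\mu\le C_{n+1}|B_R|.$$
*Here $C_{n+1}$ is Moser's constant: the supremum of $\int_0^\infty e^{w^{1+1/n}-y}dy$ over $w\ge0$ with $w(0)=0$ and $\int_0^\infty|w'|^{n+1}dy\le1$. It is finite by [M].*

*For $\Omega=B$, every constant above is best possible.*

**Theorem E.** *Let $n\ge2$ and $C>0$. There are a smooth bounded strongly pseudoconvex domain $\Omega\subset\mathbb C^n$, a pole in $\Omega$, and $t<0$ such that the Green function satisfies*
$$|\{G<t\}|>Ce^{2nt}|\Omega|.$$
*So the Błocki–Zwonek conjecture is false. However, on every bounded hyperconvex domain, $e^{-t}R(\{G\le t\})$ is nondecreasing for $t<0$.*

### Method

The starting point is the argument of Guedj, Kolev and Yeganefar [GKY, §5]; see also [BB22]. They combine the Monge–Ampère energy with Berndtsson's convexity theorem along curves of potentials, and conclude that Kähler–Einstein potentials maximize the Ding functional. On a domain, that convexity requires $S^1$-invariance.

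We apply the same mechanism to the extremal function $V_K$ of a set. This function lives on $\mathbb P^n$, where no symmetry is needed. Convexity along the ray $\max(V_K,t)$ gives a monotonicity formula for volumes. Maximality of the Fubini–Study metric bounds the limit in that formula. So, while [GKY] pass from a volume–capacity estimate to a Moser–Trudinger inequality, we go in the opposite direction, and nothing is lost in the constant.

## 2. Tools

Put $V_0=\log^+|z|$. Let $\mathcal L$ be the class of psh functions on $\mathbb C^n$ bounded above by $V_0+O(1)$, and let $\mathcal L^+$ be the class of those equal to $V_0+O(1)$. Facts (F1)–(F3) are standard; see [BT82, BT87, K, GZ, BBo].

**(F1)** Monge–Ampère measures of locally bounded psh functions do not charge pluripolar sets. They are local in the plurifine topology, in which $\{V<s\}$ and $\{V>s\}$ are open for psh $V$. If $u\le v$ are locally bounded and psh, then $\mathbf 1_{\{u=v\}}\mathrm{MA}(u)\le\mathrm{MA}(v)$. For $w\in\mathcal L^+$, the measure $\mathrm{MA}(w)$ has mass one.

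**(F2)** The energy $\mathcal E:\mathcal L^+\to\mathbb R$ is determined by $\mathcal E(V_0)=0$ and
$$\mathcal E(w_1)-\mathcal E(w_0)=\int_0^1\!\!\int(w_1-w_0)\,\mathrm{MA}\big((1-\theta)w_0+\theta w_1\big)\,d\theta .$$
It satisfies $\mathcal E(w+c)=\mathcal E(w)+c$ and
$$\mathcal E(w_1)-\mathcal E(w_0)\ge\int(w_1-w_0)\,\mathrm{MA}(w_1).$$
It is continuous along decreasing sequences with limit in $\mathcal L^+$. If $w_0\le w_1$, then $\mathcal E(w_0)\le\mathcal E(w_1)$, with equality only if $w_0=w_1$.

**(F3)** Let $L$ be a nonpluripolar compact set and $q\in C(L)$. The upper regularization $V_{L,q}$ of $\sup\{w\in\mathcal L:w\le q\text{ on }L\}$ belongs to $\mathcal L^+$. It is at most $q$ on $L$ outside a pluripolar set, and $\mathrm{MA}(V_{L,q})$ is carried by $\{z\in L:V_{L,q}=q\}$. We write $V_L=V_{L,0}\ge0$. Adding a pluripolar set to $L$ does not change $V_L$.

We also use three deeper theorems.

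**(T1)** (Rumely [R]; Berman–Boucksom [BBo].) For nonpluripolar compact $K$,
$$\log R(K)=-\tfrac{n+1}n\,\mathcal E(V_K).$$

For $w\in\mathcal L^+$, the weight $2(n+1)w$ extends to a bounded semipositive metric on $-K_{\mathbb P^n}=\mathcal O(n+1)$. In particular, $dd^cw$ extends to a current on $\mathbb P^n$. In these terms the other two theorems read as follows.

**(T2)** (Berndtsson [Be, Theorems 1.1 and 1.2].) Let $I$ be an open interval. Suppose that $(z,\tau)\mapsto w_{\operatorname{Re}\tau}(z)$ is psh for $\operatorname{Re}\tau\in I$, and that $|w_t-V_0|\le C$. Then
$$t\mapsto\log\int_{\mathbb C^n}e^{-2(n+1)w_t}d\mu$$
is concave. If it is affine and $t_1\in I$, then the flow $F_s$ of some holomorphic vector field on $\mathbb P^n$ satisfies $F_s^*dd^cw_{t_1+s}=dd^cw_{t_1}$ whenever $t_1+s\in I$.

**(T3)** (Ding–Tian [DT] and Bando–Mabuchi [BM]; for bounded potentials, [BBGZ, Be].) The Ding functional
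$$\mathcal D(w)=\log\int_{\mathbb C^n}e^{-2(n+1)w}d\mu+2(n+1)\mathcal E(w)$$
has a finite maximum $\mathcal D_*$ on $\mathcal L^+$. Its maximizers are exactly the Fubini–Study potentials $\frac12\log Q(1,z)$, where $Q$ is a positive definite Hermitian form on $\mathbb C^{n+1}$.

For every invertible complex affine map $F$ we have
$$\mathcal D(w\circ F)=\mathcal D(w).\tag{3}$$
Indeed, by (F2) and a change of variables, the difference of the two sides does not depend on $w$. Taking suprema over $w$ shows that it is zero.

## 3. A monotonicity formula

**Proposition 1.** *For every $V\in\mathcal L^+$, the function*
$$A(t)=\frac{|\{V\le t\}|}{\omega e^{2nt}}$$
*is bounded and nondecreasing on $\mathbb R$.*

*Proof.* The function $A$ is right-continuous. Since $V-V_0$ is bounded, $A$ is bounded, and it is bounded away from zero for large $t$. Put $v_t=\max(V,t)$. By Fubini's theorem,
$$J(t):=\int e^{-2(n+1)v_t}d\mu=2(n+1)\omega\int_t^\infty e^{-2s}A(s)\,ds.\tag{4}$$

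The function $\max(V(z),\operatorname{Re}\tau)$ is psh, so (T2) applies on every bounded interval. Hence $\ell(t)=\log J(t)+2t$ is concave on $\mathbb R$. By (4), $\ell$ stays bounded as $t\to+\infty$. Therefore $\ell$ is nondecreasing.

Taking right derivatives in (4) gives
$$2(n+1)\omega A(t)=e^{\ell(t)}\big(2-\ell'_+(t)\big).$$
Both factors on the right are nonnegative and nondecreasing. ∎

The step from concavity and boundedness to monotonicity is borrowed from the Berndtsson–Lempert proof of the Ohsawa–Takegoshi theorem [BL].

## 4. Proof of Theorem A

**Lemma 2.** *Let $K$ be compact and nonpluripolar. Let $\chi:\mathbb R\to\mathbb R$ be smooth and convex, with $\chi'>0$ and with $\chi(s)-s$ bounded on $[0,\infty)$. Then*
$$\mathcal E(\chi\circ V_K)=\mathcal E(V_K)+\mathcal E(\chi\circ V_0).$$

*Proof.* Put $V=V_K$ and $\nu=\mathrm{MA}(\chi\circ V)$. We first show that
$$\nu(V\le s)=\chi'(s)^n\qquad(s\ge0).\tag{5}$$
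Fix $s>0$ and let $p=\chi'(s)$.

Let $\chi_1$ equal $\chi$ to the left of $s$, and the tangent line of $\chi$ at $s$ to the right. Then $p^{-1}\chi_1\circ V\in\mathcal L^+$, so $\mathrm{MA}(\chi_1\circ V)$ has mass $p^n$. By locality, $\nu(V<s)\le p^n$.

Let $\chi_2$ equal the tangent line to the left of $s$, and $\chi$ to the right. Then $\mathrm{MA}(\chi_2\circ V)$ has mass one. On $\{V<s\}$ it equals $p^n\mathrm{MA}(V)$, which has mass $p^n$ there by (F3). On $\{V>s\}$ it equals $\nu$. Hence $\nu(V>s)\le1-p^n$.

So $\nu(V<s)\le\chi'(s)^n\le\nu(V\le s)$ for all $s>0$. Since $\chi'$ is continuous, (5) follows.

Now apply (5) to $\chi^\theta(s)=(1-\theta)s+\theta\chi(s)$. The push-forward of $\mathrm{MA}(\chi^\theta\circ V)$ under $V$ does not depend on $K$. By (F2), neither does
$$\mathcal E(\chi\circ V)-\mathcal E(V)=\int_0^1\!\!\int(\chi(V)-V)\,\mathrm{MA}(\chi^\theta\circ V)\,d\theta .$$
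Evaluating at $K=\bar B$ proves the lemma. ∎

### The inequality

We may assume $|K|>0$. Put $V=V_K$, take $A$ from Proposition 1, and let $A_\infty=\lim_{t\to\infty}A(t)$. For the rest of this section,
$$\chi(s)=\tfrac12\log(1+e^{2s}).$$

Let $k(s)=-\frac d{ds}(1+e^{2s})^{-n-1}$. Then $e^{2ns}k(s)$ is positive and integrable, and
$$\int e^{-2(n+1)\chi(V-t)}d\mu=\omega e^{2nt}\int_{\mathbb R}A(s+t)\,e^{2ns}k(s)\,ds .$$
The same formula holds for $V_0$, with $A$ replaced by $\mathbf 1_{[0,\infty)}$. By dominated convergence, the ratio of the two integrals tends to $A_\infty$ as $t\to\infty$.

Next,
$$\chi(V_0(e^tz)-t)=\tfrac12\log\big(1+\max(|z|^2,e^{-2t})\big)$$
converges uniformly to $\frac12\log(1+|z|^2)$. By (3) and (T3), $\mathcal D(\chi(V_0-t))\to\mathcal D_*$.

Finally, Lemma 2 and (T1) give
$$2(n+1)\big[\mathcal E(\chi(V-t))-\mathcal E(\chi(V_0-t))\big]=-2n\log R(K).$$
Together these three facts yield
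$$\lim_{t\to\infty}\mathcal D(\chi(V-t))=\mathcal D_*+\log\frac{A_\infty}{R(K)^{2n}}.\tag{6}$$
By (T3), $A_\infty\le R(K)^{2n}$. Since $V=0$ almost everywhere on $K$, Proposition 1 gives
$$|K|\le\omega A(0)\le\omega A_\infty\le\omega R(K)^{2n}.\tag{7}$$

### Ellipsoids give equality

If $K$ is the union of an ellipsoid and a pluripolar set, then $V=V_0\circ F$ with $F$ affine. Hence $\omega A_\infty=|K|$. By (3), the limit in (6) is $\mathcal D_*$. So $|K|=\omega R(K)^{2n}$.

### Equality forces an ellipsoid

Suppose $|K|=\omega R(K)^{2n}>0$. By (7), $A$ is constant on $[0,\infty)$, and the limit in (6) is $\mathcal D_*$. By (4), $J(t)=e^{-2t}J(0)$ for $t\ge0$.

*Step 1. There is an invertible complex affine map $F$ with*
$$V=\max(V\circ F-1,\,0).\tag{8}$$

Apply the second part of (T2) to $v_t=\max(V,t)$, with $I=(0,2)$ and $t_1=1$. Since $|v_t-v_{t'}|\le|t-t'|$, the conclusion persists at $s=\pm1$. Thus $F=F_1\in\mathrm{Aut}(\mathbb P^n)$ satisfies
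$$F^*dd^cv_{j+1}=dd^cv_j\qquad(j=0,1).$$

Lift $F$ to $\tilde F\in GL_{n+1}(\mathbb C)$. Let $H_j$ be the psh extension to $\mathbb C^{n+1}$ of $\log|Z_0|+v_j(Z'/Z_0)$, where $Z=(Z_0,Z')$. Then $H_{j+1}\circ\tilde F-H_j$ descends to a pluriharmonic function on $\mathbb P^n$, so it is a constant $c_j$.

The substitution $Z=(Z_0,Z_0z)$ shows that $\{H_j<0\}\subset\mathbb C^{n+1}$ has volume $\frac\pi{n+1}J(j)$. Therefore
$$|\det\tilde F|^{-2}J(j+1)=e^{-2(n+1)c_j}J(j)\qquad(j=0,1).$$
As $J(1)/J(0)=J(2)/J(1)$, we get $c_0=c_1$. After multiplying $\tilde F$ by a scalar, we may assume $c_0=c_1=0$.

Composing the identity $H_2=\max(H_1,\log|Z_0|+2)$ with $\tilde F$ gives
$$H_1=\max\big(H_0,\ \log|Z_0\circ\tilde F|+2\big).$$
On the cone over the nonempty open set $\{V<1\}$, we have $H_1=\log|Z_0|+1>H_0$. So $|Z_0\circ\tilde F|=e^{-1}|Z_0|$ on an open set, and hence everywhere. Thus $F$ preserves the hyperplane at infinity, which means that it is affine. The identity $H_1\circ\tilde F=H_0$ now reads $v_1\circ F-1=V$. This is (8).

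*Step 2. We construct a maximizer of $\mathcal D$.*

Let $F^j$ be the $j$-th iterate of $F$, and put $W_j=V\circ F^j-j$. By (8), $W_j=\max(W_{j+1},-j)$. So $W_j$ decreases to a function $W$ with $\max(W,0)=V$.

Set $\chi(-\infty)=0$. Then $\chi\circ W_j$ decreases to $\chi\circ W$, and $V\le\chi\circ W\le V+\frac12\log2$. Hence $\chi\circ W\in\mathcal L^+$. By (F2), monotone convergence, (3) and (6),
$$\mathcal D(\chi\circ W)=\lim_j\mathcal D(\chi\circ W_j)=\lim_j\mathcal D(\chi(V-j))=\mathcal D_*.$$
By (T3), $1+e^{2W}=Q(1,z)$ for a positive definite Hermitian form $Q$. Therefore
$$E:=\{V=0\}=\{W\le0\}=\{Q(1,z)\le2\}.$$
This set has volume $\omega A(0)=|K|>0$, so it is an ellipsoid.

By (F3), $K\setminus E$ is pluripolar. Hence $E\setminus K$ has measure zero. It is also relatively open in $E$, so it is empty. This proves Theorem A. ∎

## 5. Condensers, and the proof of Theorem B

The next lemma is a several-variable form of Grötzsch's inequality. Its proof uses a one-sided version of the Berman–Boucksom formula for the derivative of the energy of an envelope [BBo].

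**Lemma 3.** *Let $L\subset\mathbb C^n$ be compact, and let $D\subset L$ be open in $\mathbb C^n$. Let $h\in C(L)$ be psh in $D$, with $-1\le h\le0$ and $h=0$ on $L\setminus D$. Suppose $M=\int_D\mathrm{MA}(h)<\infty$, and let $K\subset\{h=-1\}$ be compact and nonpluripolar. Then $M>0$ and*
$$\log\frac{R(L)}{R(K)}\ge M^{-1/n}.$$
*If equality holds, then $V_K\le M^{-1/n}$ on $D$.*

*Proof.* For $s\ge0$ put $\psi_s=V_{L,sh}$. Since $h$ is continuous, $\psi_s\le sh$ everywhere in $D$. By (F3), $\mathrm{MA}(\psi_s)$ is carried by the subset of $L$ where $\psi_s=sh$. So (F1) gives $\mathrm{MA}(\psi_s)\le s^n\mathrm{MA}(h)$ on $D$. As $h$ vanishes on $L\setminus D$,
$$\int_Lh\,\mathrm{MA}(\psi_s)\ge-s^nM.$$

Let $0\le r<s$. Almost everywhere with respect to $\mathrm{MA}(\psi_s)$, we have $\psi_s=sh$ and $\psi_r\le rh$. By (F2),
$$\mathcal E(\psi_s)-\mathcal E(\psi_r)\ge\int(\psi_s-\psi_r)\,\mathrm{MA}(\psi_s)\ge-(s-r)s^nM.$$
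Summing over finer and finer partitions of $[0,s]$ gives
$$\mathcal E(\psi_s)\ge\mathcal E(V_L)-\frac{s^{n+1}M}{n+1}.$$

Every competitor in the definition of $\psi_s$ is at most $-s$ on $K$. Hence $\psi_s+s\le V_K$. By (T1),
$$\frac n{n+1}\log\frac{R(L)}{R(K)}=\mathcal E(V_K)-\mathcal E(V_L)\ge\mathcal E(\psi_s+s)-\mathcal E(V_L)\ge s-\frac{s^{n+1}M}{n+1}.$$
This holds for all $s\ge0$, so $M>0$. Taking $s=M^{-1/n}$ proves the inequality.

In the case of equality, $\mathcal E(V_K)=\mathcal E(\psi_s+s)$ for this $s$. Then $V_K=\psi_s+s$ by (F2), and so $V_K\le s$ on $D$. ∎

For $u\in\mathcal P(\Omega)$ and $t<0$, write
$$t_0=\min u,\qquad K_t=\{u\le t\},\qquad m(t)=\int_{\{u<t\}}\mathrm{MA}(u).$$
The sets $K_t$ are compact in $\Omega$. The function $m$ is finite, nondecreasing and left-continuous.

**Proposition 4.** *We have $m>0$ on $(t_0,0)$. For $t_0<a<b<0$,*
$$\log\frac{R(K_b)}{R(K_a)}\ge\int_a^bm(s)^{-1/n}ds.\tag{9}$$
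*Consequently, for $t_0<t<0$,*
$$(|K_t|/\omega)^{1/2n}\le R(K_t)\le R(\Omega)\exp\Big(-\int_t^0m(s)^{-1/n}ds\Big).\tag{10}$$

*Proof.* Apply Lemma 3 with
$$L=K_b,\qquad D=\{u<b\},\qquad K=K_a,\qquad h=\frac{\max(u,a)-b}{b-a}.$$
The set $K_a$ has interior points, so it is nonpluripolar. The functions $\max(u,a)$ and $u$ agree outside the compact subset $K_a$ of $D$. By Stokes' theorem they have the same mass in $D$, so $M=m(b)/(b-a)^n$. Thus $m(b)>0$ and
$$\log\frac{R(K_b)}{R(K_a)}\ge(b-a)\,m(b)^{-1/n}.$$
Apply this on each interval of a partition of $[a,b]$. The Riemann sums of the monotone function $m^{-1/n}$ converge, which gives (9). Letting $b\to0$ and using Theorem A gives (10). ∎

*Proof of Theorem B.* For small $\varepsilon>0$, let $K^\varepsilon\subset\Omega$ be the closed $\varepsilon$-neighbourhood of $K$. We use the standard properties of its relative extremal function $u$ [K, §§4.5–4.6]. It belongs to $\mathcal P(\Omega)$, equals its minimum $-1$ on $K^\varepsilon$, and has total mass $\mathrm{Cap}(K^\varepsilon,\Omega)$. Moreover $\mathrm{Cap}(K^\varepsilon,\Omega)\to\mathrm{Cap}(K,\Omega)$ as $\varepsilon\to0$.

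Letting $t\downarrow-1$ in (10) gives
$$R(K)\le R(\Omega)\exp\big(-\mathrm{Cap}(K^\varepsilon,\Omega)^{-1/n}\big).$$
Now let $\varepsilon\to0$ and use Theorem A. This proves the inequalities.

Since $\mathrm{Cap}(\bar B_r,B)=|\log r|^{-n}$, concentric balls give equality in (2). Adding a pluripolar set changes neither side.

Conversely, suppose that equality holds in (2) and $|K|>0$. By Theorem A, $K$ is the union of an ellipsoid $E$ and a pluripolar set. With $s=\mathrm{Cap}(E,B)^{-1/n}$, we have $R(E)=e^{-s}$ and $|E|=\omega e^{-2ns}$.

The relative extremal function $h$ of $E$ in $B$ is continuous on $\bar B$. So Lemma 3 applies to $E$, $D=B$ and $L=\bar B$, and it holds with equality. Hence $B\subset\{V_E\le s\}$. The latter set is the dilate of $E$ about its centre by the factor $e^s$, and it has volume $\omega$. It is therefore $\bar B$, and $E$ is a concentric ball. ∎

## 6. Symmetrization

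The idea of a rearrangement that preserves energy rather than volume is classical in the linear theory, notably in work of Maz'ya and of Kohler-Jobin. A comparison between sublevel sets, in terms of relative capacities, is also used in [DWWZ].

*Proof of Theorem C.* For $t_0<t\le0$ put
$$\xi(t)=-\int_t^0m(s)^{-1/n}ds .$$
This function is continuous, strictly increasing and concave, with $\xi(0)=0$. Let $x_0=\lim_{t\downarrow t_0}\xi(t)\in[-\infty,0)$. Define $g=\xi^{-1}$ on $(x_0,0]$. If $x_0$ is finite, put $g=t_0$ on $(-\infty,x_0]$.

Then $g$ is bounded, continuous, nondecreasing and convex. Since $m$ is left-continuous, the left derivative of $g$ satisfies
$$g'_-(x)^n=m(g(x))\qquad(x_0<x<0).\tag{11}$$
Set
$$u^\sharp(z)=g\big(\log(|z|/R)\big),\qquad u^\sharp(0)=t_0.$$
Then $u^\sharp\in\mathcal P(B_R)$ and $\min u^\sharp=t_0$.

For $t_0<t<0$, the set $\{u^\sharp<t\}$ is the open ball of radius $Re^{\xi(t)}$. By the usual formula for radial functions, its $\mathrm{MA}(u^\sharp)$-mass is $g'_-(\xi(t))^n=m(t)$. By (10), its volume is at least $|K_t|$. For $t\le t_0$ both sublevel sets are empty, and the case $t=0$ follows by monotone convergence. ∎

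*Proof of Corollary D.* We keep the notation of the last proof.

**(a)** By Theorem C,
$$m(t)\le I_f(|\{u<t\}|)\le I_f(|\{u^\sharp<t\}|).$$
So (11) gives $g'_-(x)\le I_f(\omega R^{2n}e^{2nx})^{1/n}$ for all $x<0$. Integrating from $x$ to $0$ gives $u^\sharp\ge v$, and both claims follow from Theorem C. Equality holds if $\Omega=B$ and $\mathrm{MA}(u)=f\mu$ with $f$ radially nonincreasing.

**(b)** Passing from a function to its symmetrization preserves the numerator of the quotient and does not decrease the denominator. Hence $\lambda_1(\Omega)\ge\lambda_1(B_R)=R^{-2}\lambda_1(B)$. For ellipsoids, equality follows from an affine change of variables and Theorem A.

Suppose that $\Omega$ is smooth and strongly pseudoconvex and that equality holds. By Badiane and Zeriahi [BaZ], the infimum is attained by an eigenfunction $u\in\mathcal P(\Omega)$. Then $u$ and $u^\sharp$ have the same $L^{n+1}$ norm. So $|\{u<t\}|=|\{u^\sharp<t\}|$ for almost every $t\in(t_0,0)$.

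For these $t$, equality holds throughout (10). By Theorem A, $K_t$ is the union of an ellipsoid $E_t$ and a pluripolar set. Since $\{u<t\}$ is open, we get $\{u<t\}\subset E_t\subset K_t$. Thus $\Omega$ is a bounded increasing union of ellipsoids, and its closure is an ellipsoid.

**(c)** By (11), $g'_-\le M^{1/n}$. Hence $u^\sharp\ge M^{1/n}\log(|z|/R)$, and
$$\int_\Omega e^{-2u}d\mu\le\int_{B_R}(|z|/R)^{-2M^{1/n}}d\mu=\frac n{n-M^{1/n}}|B_R|.$$
The functions $\max(M^{1/n}\log|z|,-j)$ on $B$ show that the constant is optimal.

**(d)** By (11),
$$\int(-u)\mathrm{MA}(u)=\int_{t_0}^0m(t)\,dt=\int_{-\infty}^0(g')^{n+1}dx.$$
Put $w(y)=-(2n)^{n/(n+1)}g(-y/2n)$. Then $w(0)=0$, and $\int_0^\infty(w')^{n+1}dy=\int_{-\infty}^0(g')^{n+1}dx\le1$. Also
$$\int_{B_R}e^{2n|u^\sharp|^{1+1/n}}d\mu=|B_R|\int_0^\infty e^{w^{1+1/n}-y}dy.$$
The inequality follows from Theorem C.

For optimality, take any competitor $w$ in the definition of $C_{n+1}$. Replacing $w'$ by the decreasing rearrangement of $|w'|$ preserves the constraint, does not decrease $w$, and makes $w$ concave and nondecreasing. By the substitution above, the truncations $\min(w,j)$ then correspond to radial functions in $\mathcal P(B)$ of energy at most one. Let $j\to\infty$. ∎

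## 7. Proof of Theorem E

Recall that the Green function $G$ of $\Omega$ with pole $w$ is the largest nonpositive psh function with $G\le\log|z-w|+O(1)$ near $w$.

**The positive statement.** Let $\Omega$ be bounded and hyperconvex. By Demailly [D], the function $\max(G,-j)$ belongs to $\mathcal P(\Omega)$ and has total mass one. Applying (9) to it, with $j$ large, gives
$$\log R(\{G\le b\})-\log R(\{G\le a\})\ge b-a\qquad(a<b<0).$$

**The counterexample.** Let $\mathbb D$ be the unit disc, and consider the pseudoconvex domain
$$\Omega_0=\{(z_1,z_2):|z_1|<1,\ |z_1z_2^2|<1\}\times\mathbb D^{n-2}.$$
For $b=(b_2,\dots,b_n)$ define
$$\Pi(a,b)=(a^2,\ b_2/a,\ b_3,\dots,b_n).$$
This maps $(\mathbb D\setminus\{0\})\times\mathbb D^{n-1}$ two-to-one onto $\Omega_0\setminus\{z_1=0\}$, and its complex Jacobian equals $2$. So $|\Pi(S)|=2|S|$ whenever $S$ is invariant under $(a,b_2)\mapsto(-a,-b_2)$. In particular, $|\Omega_0|=2\pi^n$.

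Fix $0<p<1$, and let $G$ be the Green function of $\Omega_0$ with pole $(p,0,\dots,0)$. The nonpositive function $G\circ\Pi$ extends across $\{a=0\}$ to a psh function $\tilde G\le0$ on $\mathbb D^n$. It has logarithmic poles at $(\pm\sqrt p,0)$. Put
$$\beta(a)=\frac{a^2-p}{1-pa^2}.$$

For $c\in\mathbb D^{n-1}$, consider
$$a\mapsto\tilde G(a,\beta(a)c)-\log|\beta(a)|.$$
This function is subharmonic on $\mathbb D\setminus\{\pm\sqrt p\}$. It is bounded above near $\pm\sqrt p$, and its upper limit at $\partial\mathbb D$ is at most $0$. By the maximum principle it is nonpositive.

Fix $0<r<1$. Taking $c=b/\beta(a)$, we find that $\tilde G(a,b)\le\log r$ whenever $|\beta(a)|=r$ and $b\in(r\mathbb D)^{n-1}$. The maximum principle in the variable $a$ extends this bound to
$$S=\{a\in\mathbb D:|\beta(a)|<r\}\times(r\mathbb D)^{n-1}.$$
The bound is strict on $S$, because every component of $S$ contains a pole. Hence $|\{G<\log r\}|\ge2|S|$.

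As $p\to0$, the area of $\{|\beta|<r\}$ tends to the area of $\{|a|^2<r\}$, which is $\pi r$. Therefore
$$\liminf_{p\to0}\frac{|\{G<\log r\}|}{r^{2n}|\Omega_0|}\ge\frac{2\cdot\pi r\cdot(\pi r^2)^{n-1}}{r^{2n}\cdot2\pi^n}=\frac1r .$$
Choose $r<1/C$, and then $p$ so small that the quotient on the left exceeds $C$.

Finally, exhaust $\Omega_0$ by an increasing sequence of smooth bounded strongly pseudoconvex domains $\Omega_j$ containing the pole. Their Green functions $G_j$ decrease to $G$ [K, §6.1]. So $|\{G_j<\log r\}|\to|\{G<\log r\}|$ and $|\Omega_j|\to|\Omega_0|$. For large $j$, the domain $\Omega_j$ has the required property with $t=\log r$. ∎

In this example $K=\{G_j\le t\}$ has capacity $|t|^{-n}$ in $\Omega_j$. So for $n\ge2$ no inequality of the form
$$|K|\le C_n|\Omega|\exp\big(-2n\,\mathrm{Cap}(K,\Omega)^{-1/n}\big)$$
holds on all strongly pseudoconvex domains. The transfinite radius of $\Omega$ in Theorem B cannot be replaced by its volume radius, even at the cost of a dimensional constant.

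## References

- [ACKPZ] P. Åhag, U. Cegrell, S. Kołodziej, H. H. Phạm, A. Zeriahi, *Partial pluricomplex energy and integrability exponents of plurisubharmonic functions*, Adv. Math. 222 (2009).
- [BaZ] P. Badiane, A. Zeriahi, *The eigenvalue problem for the complex Monge–Ampère operator*, J. Geom. Anal. 33 (2023), and its correction.
- [BM] S. Bando, T. Mabuchi, *Uniqueness of Einstein Kähler metrics modulo connected group actions*, Adv. Stud. Pure Math. 10 (1987).
- [BT82] E. Bedford, B. A. Taylor, *A new capacity for plurisubharmonic functions*, Acta Math. 149 (1982).
- [BT87] E. Bedford, B. A. Taylor, *Fine topology, Šilov boundary, and $(dd^c)^n$*, J. Funct. Anal. 72 (1987).
- [BJZ] S. Benelkourchi, B. Jennane, A. Zeriahi, *Polya's inequalities, global uniform integrability and the size of plurisubharmonic lemniscates*, arXiv:math/0402096.
- [BB14] R. Berman, B. Berndtsson, *Symmetrization of plurisubharmonic and convex functions*, arXiv:1204.0931.
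- [BB22] R. Berman, B. Berndtsson, *Moser–Trudinger type inequalities for complex Monge–Ampère operators and Aubin's "hypothèse fondamentale"*, arXiv:1109.1263.
- [BBo] R. Berman, S. Boucksom, *Growth of balls of holomorphic sections and energy at equilibrium*, Invent. Math. 181 (2010).
- [BBGZ] R. Berman, S. Boucksom, V. Guedj, A. Zeriahi, *A variational approach to complex Monge–Ampère equations*, Publ. Math. IHÉS 117 (2013).
- [Be] B. Berndtsson, *A Brunn–Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry*, Invent. Math. 200 (2015); arXiv:1303.4975.
- [BL] B. Berndtsson, L. Lempert, *A proof of the Ohsawa–Takegoshi theorem with sharp estimates*, J. Math. Soc. Japan 68 (2016).
- [BZw] Z. Błocki, W. Zwonek, *Estimates for the Bergman kernel and the multidimensional Suita conjecture*, arXiv:1404.7692.
- [CM] H. Chen, L. Ma, *Radial symmetry for the positive Kähler–Einstein Dirichlet problem on the ball*, arXiv:2611.21007.
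- [D] J.-P. Demailly, *Mesures de Monge–Ampère et mesures pluriharmoniques*, Math. Z. 194 (1987).
- [DWWZ] J. Deng, J. Wang, X.-J. Wang, B. Zhou, *Moser–Trudinger inequalities and the complex Monge–Ampère mean field equation*, arXiv:2611.22876.
- [DGZ] S. Dinew, V. Guedj, A. Zeriahi, *Open problems in pluripotential theory*, arXiv:1511.00705.
- [DT] W. Ding, G. Tian, *The generalized Moser–Trudinger inequality*, in Nonlinear Analysis and Microlocal Analysis, World Scientific, 1992.
- [F] J. E. Fornæss, *On a conjecture by Blocki–Zwonek*, arXiv:1507.05003.
- [GKY] V. Guedj, B. Kolev, N. Yeganefar, *Kähler–Einstein fillings*, J. London Math. Soc. 88 (2013).
- [GZ] V. Guedj, A. Zeriahi, *Degenerate Complex Monge–Ampère Equations*, EMS, 2017.
- [K] M. Klimek, *Pluripotential Theory*, Oxford University Press, 1991.
- [M] J. Moser, *A sharp form of an inequality by N. Trudinger*, Indiana Univ. Math. J. 20 (1971).
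- [P] G. Pólya, *Beitrag zur Verallgemeinerung des Verzerrungssatzes auf mehrfach zusammenhängende Gebiete*, Sitzungsber. Preuss. Akad. Wiss. (1928).
- [R] R. Rumely, *A Robin formula for the Fekete–Leja transfinite diameter*, Math. Ann. 337 (2007).
- [Ta] G. Talenti, *Some estimates of solutions to Monge–Ampère type equations in dimension two*, Ann. Scuola Norm. Sup. Pisa 8 (1981).
- [Ts] K. Tso, *On symmetrization and Hessian equations*, J. Anal. Math. 52 (1989).
- [Z] V. Zaharjuta, *Transfinite diameter, Chebyshev constants, and capacity for compacta in ℂⁿ*, Math. USSR Sb. 25 (1975).
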